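\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{nb}{Remark}
\newtheorem*{claim}{Claim}

\title{Scattering up to the ground state threshold\\ for the $L^2$-supercritical gKdV equation with $p=7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the sharp scattering theorem for the focusing (gKdV) equation with $p=7$, the first odd $L^2$-supercritical power: every $H^1$ solution below the ground state scatters. At the threshold, a solution with small gradient scatters in at least one time direction, and in the other it scatters or converges to a soliton. Tao's monotonicity formula is known to fail in this region. We restore it by adding a term built from the soliton written in the mass variable.
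\end{abstract}

\section{Introduction}

\subsection{The generalized KdV equation}

We study real solutions of
\begin{equation}\label{gkdv}\tag{gKdV}
u_t+(u_{xx}+u^p)_x=0,\qquad (t,x)\in\R\times\R .
\end{equation}
By Kenig, Ponce and Vega \cite{KPV}, the equation is locally well-posed in $H^1$, and a solution exists as long as its $H^1$ norm stays bounded. The flow preserves
\[
M(u)=\int u^2,\qquad E(u)=\frac12\int u_x^2-\frac1{p+1}\int u^{p+1}.
\]
Let $Q$ be the positive even $H^1$ solution of $Q''+Q^p=Q$, and let $Q_c(x)=c^{\frac1{p-1}}Q(\sqrt c\,x)$. The solitons are the solutions $Q_c(x-ct-x_0)$.

For $p>5$ the solitons are unstable \cite{BSS,PW}. C\^ote, Martel and Merle \cite{CMM} constructed multi-solitons in this range by controlling the unstable directions, and Combet \cite{Com} classified the solutions which converge to one soliton. These works describe solutions while they stay near solitons. The basic global question is what happens to a solution which leaves the soliton on the side of small amplitude, and more generally whether any solution below the soliton can fail to disperse. For the nonlinear Schr\"odinger equation, such questions are answered by the virial identity \cite{KM,DHR,DR}. For (gKdV), the following is known.
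\begin{itemize}
\item In the defocusing case, Tao \cite{Tao} proved that the center of energy moves to the left faster than the center of mass. This monotonicity formula leads to scattering for $p=5$ (Dodson \cite{Dod}, after \cite{KKSV}) and for odd $p>5$ (Farah, Linares, Pastor and Visciglia \cite{FLPV}).
\item In the focusing case $p=5$, scattering below the mass of $Q$ was recently proved by Zhang, Liu and Li \cite{ZLL} and in \cite{crit}.
\item In the focusing case $p>5$, solutions below the ground state are global (Farah, Linares and Pastor \cite{FLP}). Scattering is obtained in \cite{sup} under stronger conditions on the mass and the energy. The same paper shows that for $p=7,9,11,13$, Tao's formula fails at some functions below the ground state \cite[Proposition 3.7]{sup}.
\end{itemize}

We reach the sharp threshold for the lowest of these powers. From now on,
\[
p=7,\qquad Q(x)=\Big(\frac2{\cosh 3x}\Big)^{1/3}.
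\]
A solution \emph{scatters} as $t\to\pm\infty$ if $e^{t\partial_x^3}u(t)$ has a limit in $H^1$. We use the two scale invariant quantities
\[
\iota(u)=\frac{M(u)^5E(u)}{M(Q)^5E(Q)},\qquad
\kappa(u)=\frac{M(u)^5\int u_x^2}{M(Q)^5\int Q_x^2}.
\]

\begin{thm}[Scattering below the ground state]\label{th1}
Let $p=7$ and let $u_0\in H^1$ satisfy $\iota(u_0)<1$ and $\kappa(u_0)<1$. Then the solution $u$ of \eqref{gkdv} with $u(0)=u_0$ is global and scatters in both time directions. Moreover, for each $\eta<1$ there is $C_\eta$ such that $\|u\|_{L^5_xL^{10}_t(\R^2)}\le C_\eta\|u_0\|_{L^2}$ when $\iota(u_0)\le\eta$.
\end{thm}

The soliton shows that the threshold is optimal. We also describe the threshold itself.

\begin{thm}[Threshold solutions]\label{th2}
Let $p=7$, $\iota(u_0)=1$ and $\kappa(u_0)<1$. Then $u$ is global and scatters in at least one time direction. If it does not scatter as $t\to+\infty$, then for some sign and some $c>0$,
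\[
\lim_{t\to+\infty}\ \inf_{x_0\in\R}\|u(t)\mp Q_c(\cdot-x_0)\|_{H^1}=0 .
\]
The same holds as $t\to-\infty$.
\end{thm}

\begin{nb}
The solutions converging to a soliton are those classified in \cite{Com}. They are generated by the eigenfunctions of \cite{PW} used in \cite{CMM}. Theorem \ref{th2} shows that those with $\kappa<1$ are pure radiation in the opposite time direction. In particular, there is no homoclinic orbit on this side of the soliton.
\end{nb}

\begin{nb}
The theorems are expected for every $p>5$, and we prove them only for $p=7$. The functional used below has an analogue for every $p$, but our proof of its monotonicity depends on explicit polynomial inequalities. We obtain nothing in the region $\kappa>1$.
\end{nb}

Theorem \ref{th1} is proved in Section \ref{s2} and Theorem \ref{th2} in Section \ref{s3}. The Appendix contains the proofs of two technical lemmas.

\subsection{Outline of proof of Theorem \ref{th1}}

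Following Kenig and Merle \cite{KM}, we reduce the problem to excluding a solution whose orbit is precompact in $H^1$ up to translations. For this we need a monotone quantity.

Tao's functional is $\int d\,dx$, where $d$ is the primitive of the energy density minus $E/M$ times the mass density. Its time derivative vanishes at $Q$, but the first variation of this derivative does not, and it takes both signs below the threshold. We cancel this first variation by adding a multiple of
\[
\int \frac{Y'(s)}{Y(s)}\,u^4\,dx ,
\]
where $s$ is the cumulative mass of $u$ and $Y$ is the density of the soliton as a function of its own cumulative mass. The mass variable is classical for the Gagliardo--Nirenberg inequality \cite{BL}. The closest earlier use is in \cite{ZLL}, where for $p=5$ one has $Y=\sin$, and the term $u^4\cot s$ enters a virial weight depending on the cumulative mass and a modified energy.

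The main point is that the derivative of the corrected functional is positive in the whole region below the ground state, including for oscillating functions far from $Q$ (Proposition \ref{main}). To prove this, we write the density of $u$ as $Y(s)h(s)$ and complete a square, which removes all second derivatives. Two Poincar\'e inequalities and the energy constraint then reduce the claim to polynomial inequalities in $h$ and in one amplitude parameter.

\section{Proof of Theorem \ref{th1}}\label{s2}

\subsection{Preliminary results}

We have $\int Q_x^2=\frac35M(Q)$ and $\int Q^8=\frac85M(Q)$. The sharp Gagliardo--Nirenberg inequality \cite{Nagy} reads
\begin{equation}\label{GN}
\int u^8\le\frac83\,\kappa(u)^{1/2}\int u_x^2 ,
\end{equation}
with equality only for the functions $aQ(bx+x_0)$. It gives $\iota\ge3\kappa-2\kappa^{3/2}$. Let
\[
\K=\{u\in H^1\setminus\{0\}:\ \iota(u)\le1,\ \kappa(u)\le1\}.
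\]
On $\K$ we have $\int u_x^2\le 6E(u)$, that is $\kappa\le\iota$, and $\kappa=1$ only at the functions $\pm Q_c(\cdot-x_0)$. Hence $\K$ is invariant under the flow, and solutions in $\K$ are global and bounded in $H^1$.

Let $\|u\|_{S(I)}=\|u\|_{L^5_xL^{10}_t(I\times\R)}$.

\begin{lem}\label{pert}
Let $u$ be a solution on an interval $I\ni0$, with $\|u(t)\|_{H^1}\le\|Q\|_{H^1}$ on $I$.
\begin{enumerate}
\item[(i)] There are $c_0,C_0>0$ such that $\|u\|_{L^\infty(I\times\R)}\le c_0$ implies $\|u\|_{S(I)}\le C_0$.
\item[(ii)] Let $v_t+(v_{xx}+v^7)_x=g_x$ and $\|v\|_{L^\infty(I\times\R)}+\|v\|_{S(I)}\le A$. If $\|u(0)-v(0)\|_{L^2}+\|g\|_{L^1_xL^2_t}$ is small enough depending on $A$, then $\|u\|_{S(I)}\le A+1$.
\item[(iii)] If $I=[0,\infty)$ and $\|u\|_{S(I)}<\infty$, then $u$ scatters as $t\to+\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{KPV}, if $v_t+v_{xxx}=g_x$, then $\|v\|_{L^\infty_tL^2_x}+\|v\|_{S}\le C(\|v(t_0)\|_{L^2}+\|g\|_{L^1_xL^2_t})$. By H\"older's inequality,
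\begin{equation}\label{hol}
\|u^7-v^7\|_{L^1_xL^2_t}\le C(\|u\|_{L^\infty}+\|v\|_{L^\infty})^2(\|u\|_S+\|v\|_S)^4\|u-v\|_S .
\end{equation}
Item (i) follows by a continuity argument. For (ii), split $I$ into a number of intervals, controlled by $A$, on which $\|v\|_S$ is small, and iterate. The same iteration applied to difference quotients of $u$ gives $u_x\in S(I)$ in case (iii). Then $u^7$ and $(u^7)_x$ belong to $L^1_xL^2_t$, and $u$ scatters.
\end{proof}

We call a solution \emph{compact on $J$} if $\{u(t,\cdot+x(t)):t\in J\}$ is precompact in $H^1$ for some function $x(t)$. For a nonzero solution, the continuity of the flow then gives
\begin{equation}\label{speed}
|x(t)-x(t')|\le C(1+|t-t'|).
\end{equation}
Let $\mathcal L(\eta)$ be the supremum of the scale invariant ratio $\|u\|_{S(\R)}/\|u(0)\|_{L^2}$ over all solutions in $\K$ with $\iota\le\eta$. It is finite for small $\eta$, by Lemma \ref{pert}(i) and $\kappa\le\iota$.

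\begin{lem}\label{comp}
Let $\eta_c\in(0,1]$ and assume $\mathcal L(\eta)<\infty$ for all $\eta<\eta_c$. Consider solutions in $\K$ with mass $M(Q)$.
\begin{enumerate}
\item[(i)] Suppose $\limsup\iota(u_n)\le\eta_c$, $\|u_n(0)\|_{L^\infty}\ge c_0$ and $\|u_n\|_{S([0,\infty))}\to\infty$. Then, up to translations and a subsequence, $u_n(0)$ converges in $H^1$. The solution issued from the limit has infinite $S([0,\infty))$ norm.
\item[(ii)] If $\iota(u)\le\eta_c$ and $\|u\|_{S([0,\infty))}=\infty$, then $u$ is compact on $[0,\infty)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) After translation and extraction, $u_n(0)=\phi+r_n$ with $\phi\ne0$ and $r_n\rightharpoonup0$ in $H^1$. The mass, the gradient norm and the energy decouple asymptotically. So $\phi$ and $r_n$ have $\kappa\le1$ for large $n$, and their energies control their gradients.

Suppose that $\|r_n\|_{H^1}$ is bounded below. Then $\iota(\phi)<\eta_c$ and $\limsup\iota(r_n)<\eta_c$. The solutions $v$ and $v_n$ with data $\phi$ and $r_n$ are thus bounded in $S(\R)$ and in $L^\infty_tH^1_x$. Any locally uniform limit of $v_n$ is a solution in these spaces with zero data, so it vanishes by \eqref{hol}. By Ascoli's theorem, $v_n\to0$ locally uniformly. Approximating $v$ in $S(\R)$ by compactly supported functions, we get $\|vv_n\|_{L^{5/2}_xL^5_t}\to0$. Hence $(v+v_n)^7-v^7-v_n^7\to0$ in $L^1_xL^2_t$. Lemma \ref{pert}(ii) now bounds $\|u_n\|_{S(\R)}$, a contradiction. So $r_n\to0$, and the last assertion follows from Lemma \ref{pert}(ii).

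(ii) The set $\mathcal T=\{t\ge0:\|u(t)\|_{L^\infty}\ge c_0\}$ is unbounded by Lemma \ref{pert}(i). By (i), $u(\mathcal T)$ is precompact up to translations. If $\mathcal T$ had arbitrarily long gaps, (i) applied at their left endpoints would give a solution bounded by $c_0$ for $t\ge0$ with infinite norm, contradicting Lemma \ref{pert}(i). So the gaps are bounded, and the continuity of the flow concludes the proof.
\end{proof}

\subsection{Main Proposition and proof of Theorem \ref{th1}}

Let $\ell=2^{1/3}M(Q)$. For $U\in H^1$ with $M(U)\le M(Q)$, define the mass variable
\[
s=s_U(x)=\frac\ell2+2^{-2/3}\Big(\int_{-\infty}^xU^2-\int_x^{\infty}U^2\Big)\in[0,\ell].
\]
Define $Y$ on $[0,\ell]$ by $Y(s_Q(x))=4^{-1/3}Q(x)^2$. Then
\[
Y'^2=1-Y^3,\qquad Y''=-\tfrac32Y^2,\qquad Y(0)=Y(\ell)=0,\qquad Y(\ell/2)=1 .
\]
We set $\chi=-\frac65\,Y'/Y$ and
\[
\lambda(U)^2=\frac{5\cdot4^{-2/3}}{2M(Q)}\int Y(s_U)U^6\,dx,\qquad \Lambda(U)=\lambda(U)^4(1-\lambda(U))^2 .
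\]
The function $\lambda$ is continuous on $H^1$, positive for $U\neq0$, and $\lambda(Q)=1$. H\"older's inequality (see Step 1 of Section \ref{sprop}) and \eqref{GN} give $\lambda^3\le\int U^8/\int Q^8$. Hence $\lambda^2\le\kappa$ when $M(U)=M(Q)$.

For $U\in H^2$ with $M(U)<M(Q)$, and with $\chi,\chi'$ evaluated at $s_U$, let
\begin{align*}
\F(U)={}&\int\Big(\frac32U_{xx}^2-14U^6U_x^2+\frac12U^{14}\Big)-\frac{E(U)}{M(Q)}\int\Big(3U_x^2-\frac74U^8\Big)\\
&+4^{-4/3}\int\Big(12\chi U^2U_xU_{xx}+2^{1/3}\chi'\Big(2U^5U_{xx}+U^4U_x^2+\frac{21}{20}U^{12}\Big)\Big).
\end{align*}

\begin{prop}\label{main}
Let $U\in H^2$ be compactly supported, with $0<M(U)<M(Q)$, $E(U)\le E(Q)$ and $\|U_x\|_{L^2}\le\|Q_x\|_{L^2}$. Then
\[
\F(U)\ge c_1\Lambda(U),\qquad c_1=10^{-3}M(Q).
\]
\end{prop}

We prove this in Section \ref{sprop}. We first turn it into a monotonicity formula.

Let $u$ be a solution in $\K$ with mass $M(Q)$, compact on $J=[0,\infty)$ or $J=\R$. A small modification of $u$ keeps $s$ away from the singularities of $\chi$. For $0<\alpha<1$, the derivative of $\iota(\alpha u(t))$ in $\alpha$ is a positive multiple of $6\int u_x^2-\frac94\alpha^6\int u^8$, which is positive by \eqref{GN}. By compactness, $\sup_J\iota(\alpha u)<1$, and clearly $\sup_J\kappa(\alpha u)<1$. We can therefore choose $c=c(\alpha)$, with $c\to1$ as $\alpha\to1$, such that $U(t,x)=\alpha c^{1/6}u(c^{3/2}t,c^{1/2}x)$ satisfies
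\[
0<M(Q)-M(U)\le1-\alpha,\qquad \sup_JE(U)<E(Q),\qquad \sup_J\|U_x\|_{L^2}<\|Q_x\|_{L^2}.
\]
The function $U$ is compact on $J$, with some center $X(t)$, and solves $U_t+(U_{xx}+\gamma U^7)_x=0$ with $\gamma=\alpha^{-6}$. Put
\begin{gather*}
\rho=U^2,\qquad e=\tfrac12U_x^2-\tfrac\gamma8U^8,\\
j_1=3U_x^2-\tfrac74\gamma U^8,\qquad j_2=\tfrac32U_{xx}^2-14\gamma U^6U_x^2+\tfrac12\gamma^2U^{14}.
\end{gather*}
Then $\rho_t+\rho_{xxx}=\partial_xj_1$ and $e_t+e_{xxx}=\partial_xj_2$. Let $\nu=\int e/\int\rho$, which is constant, and $d=\int_{-\infty}^x(e-\nu\rho)$. Fix $\zeta_0\in C_c^\infty(\R,[0,1])$ equal to $1$ on $[-2,2]$. With $\zeta=\zeta_0((x-x_*)/R)$, set
\[
G_\zeta(t)=\int\zeta^2d\,dx+4^{-4/3}\int\zeta^4\chi(s_U)U^4\,dx .
\]

\begin{lem}[Monotonicity]\label{mono}
If $[t_1,t_2]\subset J$ and $|X(t)-x_*|\le R$ on $[t_1,t_2]$, then
\begin{equation}\label{vir}
G_\zeta(t_2)-G_\zeta(t_1)\ge c_1\int_{t_1}^{t_2}\Lambda(U)\,dt-\big(C(1-\alpha)+o(1)\big)(t_2-t_1).
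\end{equation}
Here $C$ is independent of $\alpha$ near $1$, and $o(1)\to0$ as $R\to\infty$ for fixed $\alpha$, uniformly in $t_1,t_2,x_*$. Consequently,
\begin{equation}\label{avg}
\lim_{T\to\infty}\ \sup_{t\in J}\ \frac1T\int_t^{t+T}\Lambda(u(t'))\,dt'=0 .
\end{equation}
\end{lem}

\begin{proof}
All terms of \eqref{vir} are continuous in $H^1$, so we may compute with smooth solutions approximating $U$ on $[t_1,t_2]$. Since $\partial_ts_U=2^{1/3}(j_1-\rho_{xx})$, we find
\begin{align*}
\frac d{dt}\int\zeta^2d={}&\int\zeta^2(j_2-\nu j_1)-\int(\zeta^2)_{xx}(e-\nu\rho),\\
\frac d{dt}\int\zeta^4\chi U^4={}&\int\zeta^4\Big(12\chi U^2U_xU_{xx}+2^{1/3}\chi'\Big(2U^5U_{xx}+U^4U_x^2+\frac{21}{20}\gamma U^{12}\Big)\Big)\\
&+\int(\zeta^4)_x\chi\Big(4U^3U_{xx}+\frac{14}5\gamma U^{10}\Big).
\end{align*}
Let $V=\zeta U$. Then $V-U=o(1)$ in $H^1$ and $\zeta U_{xx}-V_{xx}=O(1/R)$ in $L^2$. Also $s_V-s_U=o(1)$, and both functions take values in a compact subset of $(0,\ell)$ depending on $\alpha$.

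Replacing $\gamma$ by $1$ and $\nu$ by $E(U)/M(Q)$ costs at most $C(1-\alpha)$. The only singular weight involved is in $\chi'U^{12}$, and $\chi'U^8$ is bounded uniformly in $\alpha$, because
\begin{equation}\label{hardy}
U(x)^4\le4\int_{-\infty}^xU^2\int_{-\infty}^xU_x^2 ,
\end{equation}
and likewise on $[x,\infty)$. Therefore
\[
G_\zeta'\ge\F(V)-C(1-\alpha)-o(1)(1+\|V_{xx}\|_{L^2}).
\]
For large $R$, Proposition \ref{main} applies to $V$. Moreover $\F(V)\ge\|V_{xx}\|_{L^2}^2-C_\alpha$, so a fraction $o(1)$ of $\F(V)$ absorbs the term $o(1)\|V_{xx}\|_{L^2}$. This proves \eqref{vir}.

On an interval of length $T$ we can take $R=CT$, by \eqref{speed}. Since $d(t,x)\to0$ as $|x-X(t)|\to\infty$, uniformly in $t$, we have $G_\zeta=o(T)$. Divide \eqref{vir} by $T$, let $T\to\infty$ and then $\alpha\to1$. This gives \eqref{avg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1} assuming Proposition \ref{main}]
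By Lemma \ref{pert}(iii) and the symmetry $(t,x)\mapsto(-t,-x)$, it suffices to show that $\mathcal L(\eta)<\infty$ for all $\eta<1$. Otherwise $\eta_c=\sup\{\eta:\mathcal L(\eta)<\infty\}$ lies in $(0,1)$. By scaling and symmetry, there are solutions $u_n$ in $\K$ with mass $M(Q)$, $\limsup\iota(u_n)\le\eta_c$ and $\|u_n\|_{S([0,\infty))}\to\infty$. By Lemma \ref{pert}(i), after a time translation we may assume $\|u_n(0)\|_{L^\infty}\ge c_0$.

Lemma \ref{comp} yields a solution $u$ in $\K$ with mass $M(Q)$ and $\iota(u)\le\eta_c$, compact on $[0,\infty)$. Along its orbit, $\lambda$ is bounded below by compactness, and $\lambda^2\le\kappa\le\eta_c<1$. So $\Lambda(u(t))$ is bounded below, which contradicts \eqref{avg}.
\end{proof}

\subsection{Proof of Proposition \ref{main}}\label{sprop}

In what follows, decimal numbers are exact unless they are followed by dots.

\medskip
\noindent\emph{Step 1. The mass variable.}
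Define $y$ on $(0,\ell)$ by $y(s_U(x))=4^{-1/3}U(x)^2$, and $y=0$ outside the range of $s_U$. Then $y$ is a compactly supported $H^1$ function. Where $U\ne0$,
\[
y'=\frac{U_x}U,\qquad a:=yy''+\frac12y'^2=\frac{U_{xx}}{2U},\qquad y^3=\frac{U^6}4 .
\]
Let $\av g=\ell^{-1}\int_0^\ell g\,ds$. Since $ds/\ell=U^2dx/M(Q)$, we have $2E(U)/M(Q)=\av{y'^2-y^3}$ and
\begin{equation}\label{F}
F:=\frac{\F(U)}{2M(Q)}=\av L+\av{y'^2-y^3}\,\av{-\tfrac34y'^2+\tfrac74y^3},
\end{equation}
where
\[
L=3a^2+8ay^3+4y^6+3\chi yy'a+\chi'y^2\big(a+\tfrac14y'^2+\tfrac{21}{20}y^3\big).
\]
We introduce
\[
h=y/Y,\qquad\tau=Y',\qquad w=Y^3=1-\tau^2,\qquad\dot g=Yg',\qquad b=h\ddot h+\tau h\dot h+\tfrac12\dot h^2 .
\]
Then $\dot\tau=-\frac32w$, $\dot w=3\tau w$ and
\begin{equation}\label{sub}
\begin{gathered}
y'=\tau h+\dot h,\qquad a=b+\tau h\dot h+(\tfrac12-2w)h^2,\\
\chi y=-\tfrac65\tau h,\qquad\chi'y^2=\tfrac65(1+\tfrac w2)h^2 .
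\end{gathered}
\end{equation}

We integrate by parts using $\av{\dot g+\tau g}=0$. For $g\in H^1(0,\ell)$, and for polynomials $F_0,F_1$ in $h$,
\begin{gather}
\av{\tau\dot g}=-\av{(1-\tfrac52w)g},\qquad\av{w\tau\dot g}=-\av{w(4-\tfrac{11}2w)g},\label{n1}\\
\av{b(F_0+wF_1)}=-\av{\dot h^2\big(\tfrac12F_0+hF_0'+w(\tfrac12F_1+hF_1')\big)+3w\tau h\dot hF_1},\label{n2}\\
2\av{\tau b\dot h}=\av{(1+\tfrac w2)h\dot h^2}.\label{n3}
\end{gather}
The last two identities come from the fluxes $h\dot h(F_0+wF_1)$ and $\tau h\dot h^2$. These fluxes are polynomials in $U$ and $U_x$ whose coefficients are smooth functions of $s_U$. The integrations by parts can thus be done in the variable $x$, and the zeros of $U$ cause no difficulty.

By \eqref{n1}, $\av w=\frac25$. So $[g]=\frac52\av{wg}$ is an average, and $\Var$, $\Cov$ will refer to it. We have $\lambda^2=[h^2]$ and $[h^3]=\int U^8/\int Q^8\le1$, so $0<\lambda\le1$. Set
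\[
D=\av{\dot h^2},\qquad\Delta=h^2-h^3 .
\]
By \eqref{n1}, $\av{y'^2}=D+\frac35\lambda^2$. The last term of \eqref{F} is therefore
\begin{equation}\label{nl}
(D+0.2\lambda^2+0.4[\Delta])(-0.75D+0.25\lambda^2-0.7[\Delta]).
\end{equation}

\medskip
\noindent\emph{Step 2. Completing the square.}
Let
\[
\eta=\frac{35}{198}+\frac{587}{1188}\lambda<0.671,\qquad h_0=\eta\lambda,\qquad f=\frac15(h-h_0)^2,\qquad B=b+\tau\dot f+f-1.35\,w\Delta .
\]
Primes on functions of $h$ denote derivatives in $h$. Substituting \eqref{sub} and expanding,
\begin{align*}
L-3B^2={}&b\big(2.4h_0\tau\dot h+0.6h^2-6f+w(0.3h^2-0.1h^3)\big)\\
&+\dot h^2\big(-0.3h^2+0.75wh^2-3\tau^2f'^2\big)\\
&+\tau\dot h\big(-0.6h^3-6ff'+w(-0.3h^3+8h^4+8.1\Delta f')\big)\\
&-0.15h^4-3f^2+w(0.75h^4+5.26h^5+8.1\Delta f)\\
&+w^2(3.45h^4-15.37h^5+4h^6-5.4675\Delta^2).
\end{align*}
We remove $b$ by \eqref{n2} and \eqref{n3}. The coefficient of $\dot h^2$ becomes $4.5f'^2-0.6h_0^2+w\sigma$, where
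\[
\sigma=0.48(h-h_0)^2+0.6h_0h+0.35h^3 .
\]
The coefficient of $\tau\dot h$ becomes $-(0.15h^4+3f^2)'+w(N'+\Delta k)$, where
\[
N=0.1h^4+1.34h^5+\frac{587}{2200}\Delta^2,\qquad k=(h-\lambda)\Big(\frac{63}{110}+\frac{1761}{1100}(h+\lambda)\Big).
\]
The value of $\eta$ was chosen so that $k$ vanishes at $h=\lambda$. We apply \eqref{n1} to $0.15h^4+3f^2$ and to $N$. Among the terms without derivatives, only those linear in $w$ remain. With $c_2=587/1375$, we obtain
\begin{align*}
\av L={}&3\av{B^2}+\av{(4.5f'^2-0.6h_0^2+w\sigma)\dot h^2}+\av{w\tau\dot h\Delta k}\\
&+\big[-3f^2-0.05h^4+\Delta(3.24f+0.04h^2)-c_2\Delta^2\big].
\end{align*}
Next, $\av{B^2}\ge\av B^2$, and $\av B=-D/2+[f]-0.54[\Delta]$ by \eqref{n1} and \eqref{n2}. When we add \eqref{nl}, the terms in $D^2$ cancel:
\begin{equation}\label{first}
\begin{split}
F\ge{}&4.5\av{\dot f^2}+\av{w\sigma\dot h^2}+\av{w\tau\dot h\Delta k}+D\big(0.1\lambda^2-3[f]+0.62[\Delta]-0.6h_0^2\big)\\
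&-3\Var f-0.05\Var h^2+\Cov(\Delta,3.24f+0.04h^2)-c_2[\Delta^2]+0.5948[\Delta]^2 .
\end{split}
\end{equation}

\medskip
\noindent\emph{Step 3. Poincar\'e inequalities and the energy constraint.}

\begin{claim}
For $g\in H^1(0,\ell)$,
\begin{equation}\label{poin}
\av{\dot g^2}\ge\tfrac{12}5\Var g,\qquad\av{\dot g^2}\ge\tfrac{12}5\big([|g|^3]^{2/3}-[g^2]\big),\qquad\av{w\dot g^2}\ge\tfrac32\Var g .
\end{equation}
\end{claim}

\begin{proof}
In the variable $\tau$, the average $[\,\cdot\,]$ has density proportional to $(1-\tau^2)^{m/2-1}$ with $m=8/3$, and $\av{\dot g^2}=\frac9{10}[(1-\tau^2)g_\tau^2]$. For this measure, the sharp ultraspherical inequalities (see \cite{DEKL}) state that
\[
[(1-\tau^2)g_\tau^2]\ge\frac m{r-2}\big([|g|^r]^{2/r}-[g^2]\big),\qquad 1\le r\le\frac{2m}{m-2},\quad r\ne2,
\]
and, by linearization, $[(1-\tau^2)g_\tau^2]\ge m\Var g$. This gives the first two bounds. For the third, we may assume $g(\ell/2)=0$. Then $0\le\av{w(\dot g+\frac3{2\tau}g)^2}=\av{w\dot g^2}-\frac{15}4\av{wg^2}$.
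\end{proof}

Set
\begin{gather*}
\delta=1-\lambda,\qquad\varphi=h-\lambda,\qquad v=[\varphi^2],\qquad n=[\varphi^2(h+\lambda/2)],\\
\Delta_0=\lambda^2\delta,\qquad D_0=\tfrac15\delta^2(1+2\lambda).
\end{gather*}
From $[h^2]=\lambda^2$ we get
\[
[h]=\lambda-\frac v{2\lambda},\qquad[h^3]=\lambda^3+n,\qquad[\Delta]=\Delta_0-n,\qquad[f]=f(\lambda)+\frac{\eta v}5 .
\]
The assumption $E(U)\le E(Q)$ reads $D+\frac35\lambda^2-\frac25[h^3]\le\frac15$. It implies
\begin{equation}\label{cone}
D\le D_0+0.4n,\qquad D\le\tfrac43D_0 .
\end{equation}
The first bound is a restatement. For the second, let $\lambda_3=[h^3]^{1/3}\in[\lambda,1]$. By \eqref{poin}, $\frac35\lambda^2\ge\frac35\lambda_3^2-D/4$. Hence $\frac34D\le\frac15(1-3\lambda_3^2+2\lambda_3^3)\le D_0$.

We also have
\begin{equation}\label{sig}
\sigma\ge\sigma_0h^2,\qquad\sigma_0=0.4125+0.565h_0 .
\end{equation}
Indeed, with $r=h_0/h$, this says $0.35h_0/r+0.48(r-\frac38)^2\ge0.565h_0$. The inequality is affine in $h_0$ and holds at $h_0=0$. At $h_0=0.671$, the bound $\frac1r\ge\frac{18}7-\frac{81}{49}r$ reduces it to a quadratic with negative discriminant.

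We now estimate \eqref{first}. We keep $0.4\av{\dot f^2}$ in reserve. By \eqref{poin} and \eqref{sig},
\[
4.1\av{\dot f^2}-3\Var f\ge6.84\Var f,\qquad\av{w\sigma\dot h^2}\ge\tfrac38\sigma_0\Var h^2 .
\]
Let $P(h)=\int_\lambda^h\Delta k$. Let $P_-(h)=-\int_1^h\Delta k\geq0$ for $h>1$, and $P_-=0$ otherwise. Then $P\ge-P_-$, and \eqref{n1} gives
\[
\av{w\tau\dot h\Delta k}=-[(1.6-2.2w)P]\ge-1.6[P]-2.2[wP_-].
\]
Write $\tilde f=f-f(\lambda)$, $\tilde\Delta=\Delta-\Delta_0$ and $c_3=0.5948-c_2=0.16789\ldots$ We expand the variances around the values at $h=\lambda$. The terms which are averages of a function of $h$ add up to $[\varphi^2\Pi_*]$, where
\begin{align*}
\varphi^2\Pi_*={}&(\tfrac38\sigma_0-0.05)(h^2-\lambda^2)^2+6.84\tilde f^2+\tilde\Delta\big(3.24\tilde f+0.04(h^2-\lambda^2)\big)\\
&-c_2\tilde\Delta^2-1.6P-2c_3\Delta_0\varphi^2(h+\lambda/2).
\end{align*}
The function $\Pi_*$ is a polynomial in $h$ and $\lambda$. Rounding each of its coefficients down gives
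\[
\Pi_*\ge\Pi:=p_0+p_1h+p_2h^2-0.1632h^3,
\]
\begin{align*}
p_0&=0.1746\lambda^2-1.0212\lambda^3+0.9666\lambda^4,\\
p_1&=0.7034\lambda-1.4727\lambda^2+0.7586\lambda^3,\\
p_2&=0.4102-0.289\lambda+0.1046\lambda^2 .
\end{align*}
The factor of $D$ in the fourth term of \eqref{first} equals $\lambda^2(0.12-0.62\lambda+1.2\eta(1-\eta))-0.6\eta v-0.62n$. After rounding, it is at least $\Xi=A-[\varphi^2\xi]$, where
\[
A=\lambda^2(0.2946-0.2367\lambda-0.293\lambda^2),\qquad\xi=0.1061+0.6065\lambda+0.62h .
\]
Altogether,
\begin{equation}\label{second}
F\ge(c_3-0.167)\Delta_0^2+\mathcal R+\mathcal H,
\end{equation}
where
\begin{gather*}
\mathcal R=0.167\Delta_0^2+D\,\Xi+[\varphi^2\Pi]+\mathcal Q,\qquad\mathcal Q=0.5948n^2+0.648\eta nv-0.2736\eta^2v^2,\\
\mathcal H=0.4\av{\dot f^2}-2.2[wP_-].
\end{gather*}

\medskip
\noindent\emph{Step 4. Conclusion.}
Let $z=h-1$ and
\[
\beta(z)=0.073-0.04z-0.39z^2-0.1632z^3 .
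\]
The next two lemmas are proved in the Appendix. The second expresses that $h$ can exceed $1$ substantially only where the weight $w$ is small.

\begin{lem}\label{poly}
There is a polynomial $\Psi(h)$ such that $\mathcal R\ge[\Psi]$, $\Psi\ge0$ for $0\le h\le1$, and $\Psi\ge\varphi^2\beta(z)$ for $h>1$.
\end{lem}

\begin{lem}\label{tail}
We have $\mathcal H+[\varphi^2\beta(z)\mathbf 1_{h>1}]\ge0$.
\end{lem}

Together they give $\mathcal R+\mathcal H\ge0$. By \eqref{second}, $F\ge8\cdot10^{-4}\lambda^4(1-\lambda)^2$, which proves Proposition \ref{main}. \qed

\section{Proof of Theorem \ref{th2}}\label{s3}

\begin{prop}\label{liou}
A solution $u$ in $\K$ with mass $M(Q)$ which is compact on $\R$ is equal to $\pm Q(x-t-x_0)$.
\end{prop}

\begin{proof}
On the closure of the orbit, $\lambda^2\le\kappa$ shows that $\Lambda$ vanishes only at translates of $\pm Q$. We use the notation $\rho,e,j_1,j_2,d$ for $u$ itself, with $\gamma=1$.

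\medskip
\noindent\emph{Step 1. The solution moves to the right.}
At $\pm Q$ we have $\int j_1=-M(Q)$. By \eqref{avg} and compactness, the average of $\int j_1$ over $[t,t+T]$ tends to $-M(Q)$ as $T\to\infty$, uniformly in $t$. Integrate $\rho_t+\rho_{xxx}=\partial_xj_1$ against the function $x-x(t)$, cut off at scale $CT$. This gives $x(t+T)-x(t)=T+o(T)$, uniformly in $t$. Hence
\[
x(t_2)-x(t_1)\ge\tfrac12(t_2-t_1)-C\qquad\text{for }t_1\le t_2 .
\]

\noindent\emph{Step 2. Exponential decay.}
We use the monotonicity argument of \cite{MM,LM}. Let $\psi(x)=1+\tanh(x/8)$, so that $|\psi'''|\le\psi'/16$. For $r>0$ and $t\le t_0$, set
\[
I(t)=\int\psi\big(x-x(t_0)-r+\tfrac14(t_0-t)\big)(\rho+2e)\,dx .
\]
Then
\[
I'=-\int\psi'\big(j_1+2j_2+\tfrac14(\rho+2e)\big)+\int\psi'''(\rho+2e).
\]
The integrand is nonpositive where $|u|$ is small, hence outside a fixed interval around $x(t)$. On this interval, Step 1 gives $\psi'\le C\exp(-\frac r4-\frac{t_0-t}{16})$, and the term in $u_{xx}^2$ has the good sign. Since $I(t)\to0$ as $t\to-\infty$, we obtain $I(t_0)\le C\exp(-r/4)$. Applying the same argument to $u(-t,-x)$,
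\begin{equation}\label{dec}
\int_{|x-x(t)|>r}(u_x^2+u^2)\le C\exp(-r/4)\qquad\text{for all }t\in\R .
\end{equation}

\noindent\emph{Step 3. Rigidity.}
Let $G(u)=\int d\,dx+4^{-4/3}\int\chi(s_u)u^4\,dx$. By \eqref{dec} and \eqref{hardy}, both integrands are bounded by $C\exp(-|x-x(t)|/8)$. The same holds for $U$, uniformly in $\alpha$ near $1$. So $G$ is continuous on the closure of the orbit, and we may let $R\to\infty$ and then $\alpha\to1$ in \eqref{vir}:
\[
G(u(t_2))-G(u(t_1))\ge c_1\int_{t_1}^{t_2}\Lambda(u)\,dt .
\]
By \eqref{avg}, there are sequences of times tending to $+\infty$ and to $-\infty$ along which $u$ converges to $Q$ or $-Q$, up to translations. By parity, $G(\pm Q)=0$. Hence $\Lambda(u(t))=0$ for all $t$, and $u$ is a soliton.
\end{proof}

We now prove Theorem \ref{th2}. By scaling, assume $M(u)=M(Q)$. By Theorem \ref{th1}, Lemma \ref{comp} holds with $\eta_c=1$. If $u$ does not scatter as $t\to+\infty$, it is therefore compact on $[0,\infty)$. Any limit point of $u(t,\cdot+x(t))$ as $t\to+\infty$ generates a solution which is compact on $\R$, so it is a translate of $\pm Q$ by Proposition \ref{liou}. The sign is fixed by continuity in $t$, and the convergence follows. Negative times are symmetric. If $u$ scattered in neither direction, it would be compact on $\R$, hence a soliton, contrary to $\kappa(u_0)<1$. \qed

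\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{poly}]
We use that a polynomial on an interval is at least its smallest Bernstein coefficient. All Bernstein coefficients below are of degree $5$ and are rounded down.

We have $\lambda v/2\le n$, $v\le2\lambda^2$ and $[\varphi^2\xi]\le0.62n+0.6003\eta v$. Hence
\[
\mathcal Q-0.4n[\varphi^2\xi]\ge(0.0867\lambda^2+0.2039\eta\lambda-0.2736\eta^2)v^2\ge(-0.00855-0.01176\lambda+0.1206\lambda^2)v^2 .
\]
The last quadratic is positive for $\lambda\ge3/8$, and it is always at least $-(2-5\lambda)/160$. Therefore
\begin{equation}\label{quart}
\mathcal Q\ge\mathcal Q-0.4n[\varphi^2\xi]\ge-\theta v,\qquad
\theta=\begin{cases}0&\text{if }\lambda\ge3/8,\\ \lambda^2(2-5\lambda)/80&\text{if }\lambda<3/8.\end{cases}
\end{equation}

\medskip
\noindent\emph{Case 1: $\lambda\ge3/8$.}
By \eqref{poin} and \eqref{cone}, $[h]^2\ge\lambda^2-\frac59D_0\ge\lambda^2(1-\frac8{15}\delta)^2$. The second inequality amounts to $\delta(1+2\lambda)/(9\lambda^2)\le\frac{16}{15}-\frac{64}{225}\delta$, which by monotonicity need only be checked at $\lambda=3/8$. Thus
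\[
D\ge\tfrac{12}5\Var h=1.2(1+[h]/\lambda)v\ge(1.76+0.64\lambda)v .
\]
Let $\mu=A+0.278\lambda^4>0$. By \eqref{cone},
\[
D\,\Xi\ge(1.76+0.64\lambda)\mu v-(D_0+0.4n)(0.278\lambda^4+[\varphi^2\xi]).
\]
Since $0.278\lambda^4D_0\le0.167\Delta_0^2$, it follows from \eqref{quart} that $\mathcal R\ge[\Psi]$, where
\begin{align*}
\Psi&=\varphi^2(q_0+q_1h+p_2h^2-0.1632h^3),\\
q_0&=-0.02122-0.1213\lambda+0.756756\lambda^2-0.927788\lambda^3+0.546112\lambda^4-0.0652\lambda^5,\\
q_1&=-0.124+0.7034\lambda-1.1007\lambda^2+0.5106\lambda^3-0.1112\lambda^4 .
\end{align*}
The Bernstein coefficients on $[3/8,1]$, listed from $\lambda=1$ to $\lambda=3/8$, are
\[
\begin{array}{c|rrrrrr}
q_0&0.167&0.108&0.073&0.047&0.021&0.001\\
q_1&-0.122&-0.071&-0.029&0.002&0.018&0.009\\
p_2&0.225&0.235&0.249&0.267&0.290&0.316
\end{array}
\]
So $q_0\ge0$, $q_0+q_1\ge0$ and $p_2\ge0.225$, which gives $\Psi\ge0$ on $[0,1]$. Also $q_0+q_1+p_2\ge0.27$ and $q_1+2p_2\ge0.328$. For $h>1$ this gives
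\[
\Psi/\varphi^2\ge0.1068-0.1616z-0.2646z^2-0.1632z^3\ge\beta(z).
\]

\noindent\emph{Case 2: $\lambda<3/8$ and $\Xi\ge0$.}
A discriminant computation shows $0.167\Delta_0^2\ge\lambda^2A/3$, and $A\ge[\varphi^2\xi]$ by assumption. So we may take $\Psi=\varphi^2(\Pi+\lambda^2\xi/3-\theta)$. The constant term of the last factor is at least $\lambda^2(0.1849-0.7566\lambda+0.9666\lambda^2)\ge0$. Moreover $p_1\ge0$ and $p_2\ge0.316$. Hence $\Psi\ge\varphi^2h^2(0.316-0.1632h)$, which gives both required bounds.

\medskip
\noindent\emph{Case 3: $\lambda<3/8$ and $\Xi<0$.}
Now $D\,\Xi\ge(D_0+0.4n)\Xi$. By \eqref{quart},
\[
\mathcal R\ge c\lambda^2+[\varphi^2(r_0+r_1h+p_2h^2-0.1632h^3)],
\]
where
\begin{align*}
c&=0.05892-0.04734\lambda-0.06836\lambda^2-0.07414\lambda^3+0.24812\lambda^4-0.1172\lambda^5,\\
r_0&=-0.02122-0.1213\lambda+0.21326\lambda^2-0.57832\lambda^3+0.67666\lambda^4-0.0586\lambda^5,\\
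r_1&=-0.124+0.7034\lambda-0.98286\lambda^2+0.41592\lambda^3-0.1172\lambda^4 .
\end{align*}
Since $[h^2]=\lambda^2$ and $[\varphi^2]=2[h\varphi]$, we may take
\[
\Psi=h\big(ch+2r_0\varphi+\varphi^2(r_1+p_2h-0.1632h^2)\big).
\]
For $h\le\lambda$ this is nonnegative, because $c>0$, $r_0\le-0.02$ and $r_1|\varphi|\ge-\lambda(0.124-0.33\lambda)\ge-0.012$.

For $h\ge\lambda$, let $a_3=p_2-0.1632(1+\lambda)\ge0.092$ and write
\[
\Psi/h=c\lambda+a_1\varphi+a_2\varphi^2+a_3\varphi(\varphi-0.255)^2+0.1632\varphi^3(1-h),
\]
with
\[
a_1=c+2r_0-0.255^2a_3,\qquad a_2=r_1+\lambda(p_2-0.1632\lambda)+0.51a_3 .
\]
Let $\alpha_0=0.0589-0.073\lambda$, $\alpha_1=0.26-0.1\lambda$ and $\alpha_2=0.83-1.06\lambda$. The Bernstein coefficients on $[0,3/8]$, starting from $\lambda=0$ and in units of $10^{-5}$, are
\[
\begin{array}{c|rrrrrr}
c-\alpha_0&2&194&290&251&136&15\\
a_1+\lambda\alpha_1&41&37&387&441&183&59\\
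a_2-\lambda\alpha_2&197&594&539&306&123&172
\end{array}
\]
On this interval, $4\alpha_0\alpha_2\ge\alpha_1^2$ and $\varphi_1:=\alpha_1/(2\alpha_2)\le0.258$. Hence
\[
\Psi/h\ge\lambda\alpha_2(\varphi-\varphi_1)^2+a_3\varphi(\varphi-0.255)^2+0.1632\varphi^3(1-h),
\]
which is nonnegative for $h\le1$. For $h>1$ we have $5/8\le\varphi=\delta+z\le h$, so $(1-0.258/\varphi)^2\ge0.344$. The function $\lambda\alpha_2+a_3\delta$ is concave in $\lambda$, and it is at least $0.219$ at both endpoints. Therefore
\[
\Psi/\varphi^2\ge0.344h(0.219+0.092z)-0.1632zh^2\ge\beta(z).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{tail}]
We first prove the pointwise bound
\begin{equation}\label{supb}
(h(s)-[h])^2\le\ell D\,(1/Y(s)-0.747).
\end{equation}
The distribution function of $[\,\cdot\,]$ is $\Phi=(s-Y\tau)/\ell$, and $h(s)-[h]=\int_0^s\Phi h'-\int_s^\ell(1-\Phi)h'$. By symmetry we may assume $s\le\ell/2$. The Cauchy--Schwarz inequality gives \eqref{supb} with the last factor replaced by
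\[
\Gamma=\int_s^{\ell/2}\frac{1-2\Phi}{Y^2}+2\int_0^{\ell/2}\frac{\Phi^2}{Y^2}.
\]
We have $\ell=\frac23\mathrm B(\frac13,\frac12)=2.80436\ldots$ and $I_1:=\int_0^{\ell/2}Y=\frac13\mathrm B(\frac23,\frac12)=0.8623\ldots$ As a function of $\tau\in[0,1]$, $1-2\Phi$ is concave with derivative $10Y/(3\ell)$, and it equals $\tau$ at both endpoints. So $1-2\Phi=\tau+\varrho$ with $0\le\varrho\le0.19\tau$. Consequently,
\begin{align*}
\Gamma&\le\frac1Y-1+\int_0^{\ell/2}\frac{(1-\tau)^2}{2Y^2}+1.095\int_0^{\ell/2}\frac{\tau\varrho}{Y^2}\\
&=\frac1Y-I_1+1.095\Big(\frac32I_1-\frac{10}{3\ell}\Big)\le\frac1Y-0.747 .
\end{align*}
The two integrals are computed from $((1-\tau)/Y)'=(1-\tau)/Y^2+Y/2$ and $\int\tau\varrho/Y^2=\int\varrho'/Y$. This proves \eqref{supb}.

Consider a point where $h>1$, and define $\vartheta>0$ by $1/Y=0.747+\vartheta^2/2.244$. By \eqref{supb}, \eqref{cone} and $[h]\le\lambda$, we have $\varphi=\delta+z\le\vartheta\delta(1-\delta/3)$. Hence
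\[
\vartheta>1,\qquad z\le\frac{3(\vartheta-1)^2}{4\vartheta},\qquad\frac z\varphi\le1-\frac1\vartheta .
\]
Using $\vartheta(\vartheta+1)\ge(3+2\sqrt2)(\vartheta-1)$ and $0.0909\vartheta^3-0.8477\vartheta+1\ge0$, we deduce
\begin{equation}\label{Yb}
1/Y\ge r:=1.19+3.45z,\qquad Yz/\varphi\le0.204 .
\end{equation}
From the definition of $k$,
\[
P_-\le\varphi z^2m(z),\qquad m(z)=1.888+3.051z+1.745z^2+0.321z^3 .
\]
By \eqref{Yb}, it follows that $2.2wP_-\le0.449\,\varphi^2zm(z)/r^2$.

Let $P_+=0.16\varphi^2zh^2$ for $h>1$, and $P_+=0$ otherwise. We apply \eqref{n1} to $P_+(h)$ and use
\[
0.4f'^2\dot h^2+w\tau P_+'\dot h\ge-\frac{w^2P_+'^2}{1.6f'^2}.
\]
This gives
\[
0.4\av{\dot f^2}\ge\big[\mathbf 1_{h>1}\big((1.6-2.2w)P_+-0.04w\varphi^2h^2\omega^2\big)\big],\qquad\omega=\frac{2zh+\varphi(h+2z)}{h-h_0}.
\]
Since $\lambda-h_0\ge0.49h_0$ and $h_0\le0.671$,
\[
\omega=1+5z+\frac{2zh_0-(1+3z)(\lambda-h_0)}{h-h_0}\le1+5z+\frac{0.671(0.53z-0.49)_+}{z+0.329}\le1+5.1z .
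\]
As $w\le r^{-3}$, it remains to show that for $z\ge0$,
\[
(\beta(z)+0.256zh^2)r^3-0.449zm(z)r-0.352zh^2-0.04h^2(1+5.1z)^2\ge0 .
\]
The left-hand side is a polynomial in $z$ whose coefficients of degree $4$, $5$ and $6$ are positive. It is at least $0.083-0.415z-0.69z^2+5.6z^3$. Since $z^3\ge0.4z^2-0.04z$, this is at least $0.083-0.639z+1.55z^2$, which is positive.
\end{proof}

\end{document}
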